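\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\bbC}{\mathbb{C}}\newcommand{\bbD}{\mathbb{D}}\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbR}{\mathbb{R}}\newcommand{\bbP}{\mathbb{P}}\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\QD}{\mathrm{QD}}\newcommand{\LF}{\mathrm{LF}}\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\CLE}{\mathrm{CLE}}\newcommand{\CR}{\mathrm{CR}}\newcommand{\MQM}{\mathrm{MQM}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cE}{\mathcal{E}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}\newcommand{\cR}{\mathcal{R}}\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}\newcommand{\fm}{\mathfrak{m}}\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\cp}{cap}\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
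\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thma}{Theorem A}

\title{The genus zero S-matrix of the $c=1$ string\\ via conformal welding of random surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When Liouville quantum gravity (LQG) surfaces are conformally welded, the density of the random modulus is a Liouville correlation function times a matter partition function. Its total mass is therefore a string amplitude. We compute this mass for the sphere with any number of marked points at the critical parameter $\kappa=\gamma^2=4$, where the matter is a free boson. The answer is the tree-level S-matrix of matrix quantum mechanics, multiplied by explicit leg factors. This proves the duality between the $c=1$ string and matrix quantum mechanics in genus zero, for generic Euclidean momenta of size less than $1/2$. That range meets every kinematic chamber. We also compute the corresponding disk amplitudes. The proof cuts the surface along a nested $\CLE_4$ and solves the resulting loop equation by an integral over the boundary of the Fermi sea.
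\end{abstract}

\section{Introduction}
Liouville quantum gravity (LQG) originates in Polyakov's formulation of string theory~\cite{Pol81}, where a scattering amplitude is the integral over moduli space of a Liouville correlation function against a matter correlation function. Liouville conformal field theory (LCFT) now has a probabilistic construction~\cite{DKRV16}, and its structure constants are known~\cite{KRV20}. On the matter side, the Schramm-Loewner evolution (SLE) and the conformal loop ensemble (CLE) describe the interfaces of critical planar models. The two sides are tied together by conformal welding~\cite{She16}.

Sun and Yu~\cite{SY23} showed that welding produces integrands of Polyakov's type. For several configurations on the disk with $\kappa<4$, they proved that the density of the modulus of the welded surface is an LCFT correlation function times an SLE partition function. For flow lines of the Gaussian free field (GFF), the second factor is the Coulomb gas function $\prod_{i<j}(x_j-x_i)^{\rho_i\rho_j/2\kappa}$. Among the directions they propose are the case $\kappa=4$ and the sphere with many marked points.

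These two directions meet at a classical problem. On the sphere with $\kappa=4$, the product of the Coulomb gas function and the LCFT correlation function is the integrand of the \emph{$c=1$ string}, or string theory in two spacetime dimensions. Since about 1990 this theory has been believed to be equivalent to \emph{matrix quantum mechanics} (MQM), a system of free fermions in an inverted harmonic potential; see~\cite{Kle91,GM93}. The MQM amplitudes are explicit~\cite{Pol91,MP92,MPR92}, but the worldsheet integrals are hard to evaluate. Di Francesco and Kutasov~\cite{DK92} computed them at resonant momenta, where the Liouville interaction reduces to a free field integral, and extrapolated. Balthazar, Rodriguez and Yin~\cite{BRY19} tested the four-point amplitude by integrating conformal blocks numerically. Three points require no integration and are covered by the DOZZ formula. We are not aware of an earlier proof of the duality for four or more points.

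In this paper we prove the duality in genus zero for any number of points, in an open range of Euclidean momenta. Theorem~\ref{thm:sphere} treats the sphere. Theorem~\ref{thm:disk} treats the disk with fixed boundary length, and Corollary~\ref{cor:area} is a probabilistic consequence.

Sections~\ref{subsec:ws} and~\ref{subsec:mqm} describe the two sides of the duality. The results are stated in Section~\ref{subsec:results}, and open problems are listed in Section~\ref{subsec:future}. Section~\ref{sec:pre} collects the known results that we use, and Sections~\ref{sec:loop}--\ref{sec:amp} contain the proofs.

\subsection{Critical Liouville theory and the worldsheet integral}\label{subsec:ws}
Write $[n]=\{1,\dots,n\}$ and $q_I=\sum_{i\in I}q_i$. We call real momenta $q_1,\dots,q_n$ \emph{admissible} if $|q_i|<\frac12$ for all $i$, and $q_I\notin\bbZ$ for every nonempty $I\subset[n]$. Put $q_0=-q_{[n]}$ and $\alpha_i=2-|q_i|$.

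We work with LCFT at $\gamma=Q=2$, with cosmological constant $\mu>0$ and with area measure normalized as $\lim_{\alpha\uparrow2}(2-\alpha)^{-1}e^{\alpha\phi}d^2z$. Let $\langle\prod_iV_{\alpha_i}(z_i)\rangle$ be its correlation function on the sphere, as defined in Section~\ref{subsec:lf}. For $n\ge2$, fix $(z_0,z_1,z_2)=(\infty,0,1)$. The genus zero \emph{tachyon amplitude} is
\begin{equation}\label{eq:amp}
\cA(q_0,\dots,q_n)=\int_{\bbC^{n-2}}\ \prod_{1\le i<j\le n}|z_i-z_j|^{q_iq_j}\ \Big\langle\prod_{i=0}^nV_{\alpha_i}(z_i)\Big\rangle\,d^2z_3\cdots d^2z_n .
\end{equation}
The first factor is the correlation function of the fields $e^{iq_jX(z_j)}$ for a GFF $X$. The matter weight $q_i^2/4$ and the Liouville weight $1-q_i^2/4$ add up to $1$ at each point. The integrand is positive.

\subsection{Matrix quantum mechanics}\label{subsec:mqm}
At tree level, a state of MQM is a curve in the phase plane with light-cone coordinates $(y_+,y_-)$, namely the boundary of the Fermi sea. The vacuum is the hyperbola $y_+y_-=\hat\mu$. Throughout the paper we take
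$$\hat\mu=\pi\mu.$$
A perturbed curve can be written both as $y_+y_-=\cE_+(y_+)$ and as $y_+y_-=\cE_-(y_-)$. The compatibility condition
\begin{equation}\label{eq:polchinski}
\cE_-(y)=\cE_+\big(\cE_-(y)/y\big)
\end{equation}
is Polchinski's scattering equation~\cite{Pol91,MP92}, in the coordinates of~\cite{AKK02}.

To extract amplitudes, we work in the ring $\cR=\bbC[\lambda_1,\dots,\lambda_n]/(\lambda_1^2,\dots,\lambda_n^2)$. Write $\lambda^I=\prod_{i\in I}\lambda_i$, and write $f_I$ for the coefficient of $\lambda^I$ in $f$. Functions of elements of $\cR$ are defined by Taylor expansion. Set
$$\cE_\pm(y)=\hat\mu+\sum_{\emptyset\ne I\subset[n]}b_I^\pm\,\lambda^I\,y^{\pm q_I}.$$
The positive powers of $y$ are the sources, and they are prescribed:
\begin{equation}\label{eq:sources}
b_I^+=1_{|I|=1}\ \text{ if }q_I>0,\qquad b_I^-=1_{|I|=1}\ \text{ if }q_I<0.
\end{equation}
By Lagrange inversion, \eqref{eq:polchinski} is equivalent to
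\begin{equation}\label{eq:lagrange}
b_I^-=\sum_{P}q_I(q_I-1)\cdots(q_I-|P|+2)\ \hat\mu^{\,q_I-|P|+1}\prod_{J\in P}b_J^+ .
\end{equation}
Here $P$ runs over the set partitions of $I$, and the falling product has $|P|-1$ factors. Equations~\eqref{eq:sources} and~\eqref{eq:lagrange} determine all $b_I^\pm$ by induction on $|I|$. For $n\ge2$, one of $b^\pm_{[n]}$ vanishes, and the other gives the \emph{tree-level MQM amplitude}
\begin{equation}\label{eq:mqm}
\cA^{\MQM}(q_0,\dots,q_n)=(-1)^n\,\frac{b_{[n]}^++b_{[n]}^-}{|q_0|}.
\end{equation}
It is a power of $\hat\mu$ times a piecewise polynomial. The pieces are the \emph{kinematic chambers}, which are the open cones cut out by the hyperplanes $q_I=0$.

\subsection{Main results}\label{subsec:results}
\subsubsection{The sphere}
Define the \emph{leg factor}
$$\Lambda(q)=\pi\,\frac{\Gamma(1-|q|)}{\Gamma(|q|)}.$$

\begin{theorem}\label{thm:sphere}
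Let $n\ge2$, let $q_1,\dots,q_n$ be admissible, and suppose $|q_0|<\frac12$. Then the integral~\eqref{eq:amp} converges, and
$$\cA(q_0,\dots,q_n)=\frac1{\pi^3}\prod_{i=0}^n\Lambda(q_i)\cdot\cA^{\MQM}(q_0,\dots,q_n).$$
\end{theorem}

Since the chambers are cones, the theorem applies to an open subset of each of them. For four points, \eqref{eq:lagrange} gives
$$\cA^{\MQM}(q_0,\dots,q_3)=\Big(1-\frac{|q_1+q_2|+|q_1+q_3|+|q_2+q_3|}2\Big)\hat\mu^{\frac12\sum_{i=0}^3|q_i|-2},$$
which is the Euclidean form of the amplitude tested in~\cite{BRY19}. When $q_1,\dots,q_n>0$, it gives $\cA^{\MQM}=(-\partial_{\hat\mu})^{n-2}\hat\mu^{|q_0|-1}$, as predicted in~\cite{DK92}.

\subsubsection{The disk}
Let $D$ be a simply connected domain, with conformal radius $\CR(D,z)$ and Dirichlet Green's function $G_D(z,w)\sim-\log|z-w|$. For distinct points $(z_i)_{i\in I}$ in $D$, the matter partition function is
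\begin{equation}\label{eq:ZD}
Z_D(z_I)=\prod_{i\in I}\CR(D,z_i)^{-q_i^2/2}\prod_{i<j\text{ in }I}e^{-q_iq_jG_D(z_i,z_j)}.
\end{equation}
Let $\QD_\ell$ be the probability law of the critical quantum disk $(D,\phi)$ with boundary length $\ell$; see Section~\ref{subsec:qd}. Let $A$ be its area, let $M_\alpha=e^{\alpha\phi}d^2z$ be its subcritical chaos measures, and set
$$T_I=\int_{D^I}Z_D(z_I)\prod_{i\in I}M_{\alpha_i}(dz_i),\qquad F_I(\ell)=\QD_\ell\big[e^{-\mu A}\,T_I\big].$$
Formally, $T_I$ is the expectation over a Dirichlet GFF $X$ of the product of the tachyon fields $\int e^{\alpha_j\phi+iq_jX}$ studied in~\cite{LRV15}. On the MQM side, define
\begin{equation}\label{eq:Phi}
\Phi(\ell)=\int_0^\infty\ell\,e^{-\ell x(y)}\,dy\in\cR,\qquad x(y)=y+\frac{\cE_+(y)}{y}.
\end{equation}
Here $x=y_++y_-$ is the position coordinate along the boundary of the Fermi sea.

\begin{theorem}\label{thm:disk}
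Let $n\ge1$ and let $q_1,\dots,q_n$ be admissible. Then for all $\ell>0$,
$$F_{[n]}(\ell)=(-1)^n\prod_{i=1}^n\Lambda(q_i)\cdot\Phi_{[n]}(\ell).$$
\end{theorem}

These are the macroscopic loop amplitudes of MQM; compare~\cite{MS92}. If all $q_i>0$, then $\cE_+(y)=\hat\mu+\sum_i\lambda_iy^{q_i}$. Under $\QD_1$ the variable $\pi/A$ is a standard exponential, so inverting the Laplace transform in $\mu$ gives the following.

\begin{corollary}\label{cor:area}
If $q_1,\dots,q_n$ are admissible and positive, then $\QD_1[\,T_{[n]}\mid A\,]=\prod_{i=1}^n\Lambda(q_i)(A/\pi)^{1-q_i}$.
\end{corollary}

\subsubsection{Overview of the proof and earlier work}
The level lines of $X$ form a nested $\CLE_4$, and the outermost ones cut a critical quantum disk into independent quantum disks. This gives a nonlinear recursion for the $F_I$, which we call the loop equation. A contour rotation shows that~\eqref{eq:Phi} solves it. The equation has many solutions, which differ in their behavior as $\ell\to0$. Distinct points are separated after finitely many generations of loops, and this turns out to select exactly the condition~\eqref{eq:sources}. The chambers arise in this way.

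To pass to the sphere, we show that an $\SLE_4$ loop on a critical Liouville field encloses a quantum disk. We then compute a flux through the nested loops around $z_0$ in two ways. Measured by conformal radius, it gives the Coulomb gas factor in~\eqref{eq:amp}. Measured by quantum length, it gives the coefficient of $\ell^{2+|q_0|}$ in $F_{[n]}$. No conformal blocks are used, and the DOZZ formula enters only to normalize the leg factors.

The idea of treating the $c=1$ string as a gas of level lines is due to Kostov~\cite{Kos92}, who worked with discrete surfaces. The recursion over outermost loops appears for random planar maps in~\cite{BBG12}, and its description by a stable process in~\cite{CCM20}. Our main input is the continuum version for $\kappa=4$ due to Ang and Gwynne~\cite{AG23}, which builds on~\cite{MSW22}. The closest rigorous results we know are those of Ang, Cai, Sun and Wu~\cite{ACSW21}, who solved the CLE-decorated pair of pants, and of Sun, Wu and Xu~\cite{SWX26}, who obtained a string equation and deformed Weil-Petersson polynomials for CLE on the LQG sphere. The computation in Lemma~\ref{lem:levy} is of the same kind as theirs. For $\kappa<4$, stronger forms of Proposition~\ref{prop:weld} are proved in~\cite{AHS23,ACSW24}, and a related statement including $\kappa=4$ is in~\cite{BJ25}. Identities like~\eqref{eq:onestep} are used in~\cite{SSV22}.

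\subsection{Future directions}\label{subsec:future}
\begin{itemize}
\item Our results are limited to genus zero. The conjectured duality extends to every genus, where the MQM side is given in~\cite{MPR92}.
\item The bound $|q_i|<\frac12$ comes from the moments of the $\CLE_4$ conformal radius. The leg factor has its first pole at $|q_i|=1$. We expect Theorem~\ref{thm:sphere} to hold up to that value, and on the walls between chambers, but we do not prove this. We also do not study the worldsheet integral at complex momenta.
\item For $\gamma<2$, the Coulomb gas with a background charge should play the same role for imaginary geometry on the sphere. Its amplitudes are predicted in~\cite{DK92}.
\end{itemize}

\section{Preliminaries}\label{sec:pre}
We use probabilistic language for infinite measures, and write $M[f]$ for $\int f\,dM$. We put $|z|_+=\max(|z|,1)$. Constants $C$ may change from line to line.

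\subsection{Chaos measures and Liouville fields}\label{subsec:lf}
Let $h$ be the GFF on $\bbC$ with covariance $G(z,w)=-\log|z-w|+\log|z|_++\log|w|_+$. For a variant $\phi$ of the GFF with circle averages $\phi_\e$, and for $\alpha\in[0,2)$, let $M^\phi_\alpha=\lim_{\e\to0}\e^{\alpha^2/2}e^{\alpha\phi_\e(z)}d^2z$. By~\cite{APS19}, the limit
$$A_\phi=\lim_{\alpha\uparrow2}\,(2-\alpha)^{-1}M_\alpha^\phi$$
exists locally weakly in probability. It is twice the critical chaos of~\cite{DRSV14}, so it has no atoms and charges every open set. If $\phi$ has logarithmic singularities, these measures are defined away from the singular points.

For a conformal map $f$, write $\phi\cdot f=\phi\circ f+2\log|f'|$. Then
\begin{equation}\label{eq:coord}
A_{\phi\cdot f}=f^*A_\phi,\qquad M_\alpha^{\phi\cdot f}=|f'|^{-(2-\alpha)^2/2}f^*M^\phi_\alpha .
\end{equation}
A \emph{quantum surface} is a pair $(D,\phi)$ modulo $(D,\phi)\sim(f^{-1}(D),\phi\cdot f)$. By~\eqref{eq:coord}, $A=A_\phi(D)$ and $T_I$ are functions of the quantum surface.

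For $s\in\bbR$, let $\LF_s$ be the law of $h-(2+s)\log|\cdot|_++c$, where $c$ is sampled independently from $2e^{-(2+s)c}dc$. This is the Liouville field with an insertion of size $2-s$ at $\infty$. Further insertions are defined by
$$\LF_s^{(\alpha_i,z_i)_i}=\lim_{\e\to0}\prod_{i=1}^n\e^{\alpha_i^2/2}e^{\alpha_i\phi_\e(z_i)}\,\LF_s .$$
By Girsanov's theorem, they add $\sum_i\alpha_iG(\cdot,z_i)$ to the field and multiply the density of $c$ by a constant times $e^{\sum_i\alpha_ic}$. We use two standard properties; see~\cite{DKRV16,AHS24}. First,
\begin{equation}\label{eq:palm}
\LF_s(d\phi)\prod_iM^\phi_{\alpha_i}(dz_i)=\LF_s^{(\alpha_i,z_i)_i}(d\phi)\prod_id^2z_i .
\end{equation}
Second, if $g(z)=az+b$, then the law of $\phi\cdot g$ under $\LF_s^{(\alpha_i,g(z_i))_i}$ is
\begin{equation}\label{eq:cov}
|a|^{2-\frac{s^2}2-2n+\frac12\sum_i(2-\alpha_i)^2}\ \LF_s^{(\alpha_i,z_i)_i}.
\end{equation}
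The correlation function in~\eqref{eq:amp}, in the normalization of~\cite{KRV20}, is
$$\Big\langle\prod_{i=0}^nV_{\alpha_i}(z_i)\Big\rangle=\LF_{|q_0|}^{(\alpha_i,z_i)_{1\le i\le n}}\big[e^{-\mu A_\phi(\bbC)}\big].$$

\subsection{The three-point function}
\begin{lemma}\label{lem:dozz}
Theorem~\ref{thm:sphere} holds for $n=2$.
\end{lemma}
\begin{proof}
For $\gamma<2$, put $Q=\frac\gamma2+\frac2\gamma$, $\bar\alpha=\alpha_0+\alpha_1+\alpha_2$ and $t=(\bar\alpha-2Q)/\gamma$. Let $\rho_\gamma$ be the total mass of $(2-\gamma)^{-1}M_\gamma$ for the field
$$h+\alpha_1G(\cdot,0)+\alpha_2G(\cdot,1)+(\alpha_0-2Q)\log|\cdot|_+ .$$
Define $\rho_2$ in the same way using the critical measure. Let $l(x)=\Gamma(x)/\Gamma(1-x)$, and let $\Upsilon=\Upsilon_{\gamma/2}$ be Zamolodchikov's function. The DOZZ theorem~\cite{KRV20} states that if $\alpha_i<Q$ and $-t<\frac4{\gamma^2}\wedge\min_i\frac2\gamma(Q-\alpha_i)$, then
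\begin{equation}\label{eq:dozz}
\frac2\gamma\Gamma(t)\,\bbE[\rho_\gamma^{-t}]=\Big(\frac{\pi\,l(\gamma^2/4)}{2-\gamma}\big(\tfrac\gamma2\big)^{2-\frac{\gamma^2}2}\Big)^{-t}\frac{\Upsilon'(0)\prod_i\Upsilon(\alpha_i)}{\Upsilon(\frac{\bar\alpha}2-Q)\prod_i\Upsilon(\frac{\bar\alpha}2-\alpha_i)} .
\end{equation}
We justify the limit $\gamma\uparrow2$. All bounds below are uniform for $\gamma$ near $2$.

Apply~\eqref{eq:dozz} with three equal insertions and $t=-\frac1{10}$. The right side stays bounded, so $(2-\gamma)^{-1}M^h_\gamma(K)$ has a bounded moment of order $\frac1{10}$ for every compact $K$. Now return to our $\alpha_i$. By scaling and the Cauchy-Schwarz inequality, the contribution to $\rho_\gamma$ of the dyadic annulus of radius $r$ around $z_i$ has $p$-th moment at most $Cr^{\gamma p(Q-\alpha_i)-\gamma^2p^2}$ for $p\le\frac1{20}$. At $z_0$ we use the coordinate $1/z$. The exponent is positive for small $p$. Hence $\rho_\gamma\to\rho_2$ in probability.

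Next, place $N$ disjoint disks of radius $1/N$ in a fixed compact set. In each of them, $h$ is an independent Dirichlet GFF plus a harmonic function. Fix $K>0$. For large $N$, outside an event of probability $N^{1-K^2/3}$, all these harmonic functions exceed $-K\log N$ on the concentric disks of half the radius. In that case $\rho_\gamma\ge C^{-1}N^{-4-2K}\max_jY_j$, where the $Y_j$ are the i.i.d.\ normalized masses of the rescaled Dirichlet parts on those smaller disks. The $Y_j$ converge in law to positive variables as $\gamma\uparrow2$. So for some $\delta>0$,
$$\bbP[\rho_\gamma<\delta N^{-4-2K}]\le N^{1-K^2/3}+2^{-N}.$$
As $K$ is arbitrary, all negative moments of $\rho_\gamma$ are bounded. We may therefore take the limit in~\eqref{eq:dozz}.

At $\gamma=2$ we have $\cA=\mu^{-t}\Gamma(t)\bbE[\rho_2^{-t}]$ with $t=1-\max_i|q_i|$. The bracket in~\eqref{eq:dozz} tends to $\pi$. The four arguments in the denominator become $1$ and the three numbers $1-|q_i|$. Since $\Upsilon_1'(0)=\Upsilon_1(1)$ and $\Upsilon_1(x+1)=l(x)\Upsilon_1(x)$, we get $\cA=\hat\mu^{-t}\prod_il(1-|q_i|)$. Finally, \eqref{eq:lagrange} gives $\cA^{\MQM}=\hat\mu^{-t}$.
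\end{proof}

\subsection{$\CLE_4$ and the $\SLE_4$ loop measure}\label{subsec:cle}
A (non-nested) $\CLE_4$ in a simply connected domain $D$ is a conformally invariant random collection of disjoint simple loops that do not touch $\partial D$. Let $(D_j)_j$ be the domains they enclose. A fixed point $z$ almost surely lies in one of them, denoted $D(z)$. We need the following facts.
\begin{enumerate}[(a)]
\item (\cite{SSW09}) The ratio $\varrho=\CR(D(z),z)/\CR(D,z)$ satisfies $\bbE[\varrho^{-s^2/2}]=1/\cos(\pi s)$ for $|s|<\frac12$.
\item (The loop soup construction~\cite{SW12}) Given disjoint disks $B_i\subset D$, the $\CLE_4$ in $D$ can be coupled with independent $\CLE_4$'s in the $B_i$ so that $B_i(z)\subset D(z)$ for $z\in B_i$.
\item (Miller and Sheffield; see~\cite{ASW19}) Given the loops, let $X_j$ be independent GFFs with covariance $G_{D_j}$, and let $\sigma_j$ be independent uniform signs. Then $\sum_j(X_j+\pi\sigma_j1_{D_j})$ is a GFF with covariance $G_D$.
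\end{enumerate}

For a simple loop $\eta\subset\bbC$, let $D_\eta$ be the domain it encloses and $\cp(\eta)$ its logarithmic capacity. If $0\in D_\eta$, let $r(\eta)=\CR(D_\eta,0)$. Let $\fm$ be the $\SLE_4$ loop measure, that is, the loop intensity of the nested $\CLE_4$ on the sphere.
\begin{enumerate}[(a)]\setcounter{enumi}{3}
\item (\cite{KW16}) The measure $\fm$ is M\"obius invariant. The following two procedures give the same law for $(\eta,\eta')$. In the first, sample $\eta$ from $\fm$, and then $\eta'$ from the counting measure on a $\CLE_4$ in $D_\eta$. In the second, sample $\eta'$ from $\fm$, and let $\eta$ be the loop around $\infty$ of a $\CLE_4$ in the exterior of $\eta'$.
\item (\cite[Theorem 1.3]{ACSW24}) For $|s|<1$, the quantity
$$\mathsf R(s)=\fm\big[(\cp(\eta)/r(\eta))^{s^2/2};\ 0\in D_\eta,\ 1\le r(\eta)\le e\big]$$
is finite and positive. In particular $\mathsf R$ is continuous.
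\end{enumerate}
For $|s|<\frac12$, put $\fm_s=\cp^{s^2/2}\fm$. By (a) and (d),
\begin{equation}\label{eq:reverse}
\cos(\pi s)\int\fm_s(d\eta)\,\bbE\Big[\sum_{\eta'}G(\eta,\eta')\Big]=\int\fm_s(d\eta')\int\cK_s^*(\eta',d\eta)\,G(\eta,\eta')
\end{equation}
for $G\ge0$. The sum is over the loops of a $\CLE_4$ in $D_\eta$, and $\cK_s^*$ is a probability kernel. After the exterior is uniformized to $\bbD$, the steps of the $\cK^*_s$-chain are i.i.d.\ loops that avoid $\partial\bbD$. By the Schwarz lemma, the domains enclosed by this chain therefore increase to $\bbC$ almost surely.

\subsection{Critical quantum disks}\label{subsec:qd}
On the strip $\bbR\times(0,\pi)$, let $\psi$ be the field whose average on $\{t\}\times(0,\pi)$ is $-\sqrt2$ times a two-sided three-dimensional Bessel process at time $t$, and whose lateral part is that of an independent free boundary GFF. Let $L(\psi)$ be its critical boundary length, so that $L(\psi+c)=e^cL(\psi)$. The measure $\QD_\ell$ is the law of the quantum surface given by $\psi+\log(\ell/L(\psi))$; see~\cite{AHPS23,AG23}.

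By~\cite{AHPS23}, the area under $\QD_1$ is a constant times the duration of a Brownian half-plane excursion between two given points. That duration is a constant divided by a standard exponential variable $\mathbf e$. We fix the multiplicative constant in the definition of $L$ so that
\begin{equation}\label{eq:area}
A\overset d=\pi\ell^2/\mathbf e\quad\text{under }\QD_\ell,\qquad\text{equivalently}\qquad \QD_\ell[e^{-\mu A}]=\Phi_\emptyset(\ell).
\end{equation}

Let $\zeta$ be the L\'evy process with no negative jumps such that $\bbE[e^{-u\zeta_t}]=e^{tu^{3/2}}$. Its L\'evy measure is $x^{-5/2}dx/\Gamma(-\frac32)$. Let $\tau$ be its hitting time of $-\ell$. Under $\bbP_\ell$, let $(\ell_j)_{j\ge1}$ be the jumps of $\zeta$ before $\tau$ in decreasing order, with their law weighted by $\tau^{-1}/\bbE[\tau^{-1}]$.

\begin{thma}[\cite{AG23}]
Sample a surface from $\QD_\ell$ and an independent $\CLE_4$ on it. The boundary lengths of the quantum surfaces $S_j=(D_j,\phi)$, in decreasing order, have law $\bbP_\ell$. Given these lengths, the $S_j$ are independent with laws $\QD_{\ell_j}$.
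\end{thma}

\section{The loop equation and the Fermi sea}\label{sec:loop}
In this section we show that $\Phi$ satisfies the recursion imposed by Theorem A, and we study the linear part of that recursion. Fix admissible $q_1,\dots,q_n$. Put $x_0(y)=y+\hat\mu/y$ and $u_0=\min_{y>0}x_0(y)=2\sqrt{\hat\mu}$. Let $\cG$ be the space of bounded measurable functions on $(0,\infty)$ that are $O(\ell^{3/2+\e})$ at $0$ for some $\e>0$. Note that $\Phi_\emptyset-1\in\cG$.

\begin{lemma}\label{lem:asymp}
For $I\ne\emptyset$, the function $\Phi_I$ is bounded, and as $\ell\to0$,
$$\Phi_I(\ell)=-\Gamma(q_I)\,b_I^+\,\ell^{2-q_I}-\Gamma(-q_I)\,b_I^-\,\ell^{2+q_I}+O(\ell^3).$$
In particular $\Phi_I\in\cG$, and $|\Phi_I(\ell)|\le C\ell^2$ if $|I|\ge2$.
\end{lemma}
\begin{proof}
Expanding~\eqref{eq:Phi} gives a sum over partitions $P$ of $I$, with $k=|P|$:
$$\Phi_I(\ell)=\sum_P(-1)^k\prod_{J\in P}b_J^+\cdot\ell^{k+1}\int_0^\infty y^{q_I-k}e^{-\ell x_0(y)}dy .$$
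The integral is the Bessel function $2\hat\mu^{a/2}K_a(u_0\ell)$ with $a=q_I-k+1\notin\bbZ$. Hence $\Phi_I$ decays exponentially at infinity, and it has a unique decomposition
$$\Phi_I(\ell)=\ell^{-q_I}E_+(\ell^2)+\ell^{q_I}E_-(\ell^2)$$
with $E_\pm$ entire. The contribution of $P$ to the first summand is $(-1)^k\prod_Jb^+_J\cdot\Gamma(a)\ell^{2k-q_I}(1+O(\ell^2))$. By~\eqref{eq:sources}, $b^+_J\neq0$ forces $q_J<\frac12$. So a nonzero term has $2k-q_I>\frac32k$. The first summand is therefore $-\Gamma(q_I)b_I^+\ell^{2-q_I}+O(\ell^3)$.

Write $y_+=y$ and $y_-=\cE_+(y)/y$. By~\eqref{eq:polchinski}, we have $x=y_++y_-=y_-+\cE_-(y_-)/y_-$. The form $\ell e^{-\ell x}(dy_++dy_-)$ is exact and integrates to $0$. Changing variables to $y_-$ shows that~\eqref{eq:Phi} also holds with $\cE_-$ in place of $\cE_+$. Both steps are valid in $\cR$, because all boundary terms decay exponentially. The argument above, applied to $\cE_-$, gives the second summand. The last assertion follows from~\eqref{eq:sources}.
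\end{proof}

For an $\cR$-valued function $g$ such that $g-1$ has coefficients in $\cG$, define
$$\Psi^g(u)=u^{3/2}+\frac1{\Gamma(-3/2)}\int_0^\infty e^{-u\ell}\,(g(\ell)-1)\,\ell^{-5/2}d\ell,\qquad u>0.$$
Suppose $\Psi^g_\emptyset$ has a simple zero at $u_0$. Then $\Psi^g$ has a unique zero $u_g\in\cR$ with constant term $u_0$, and we set
\begin{equation}\label{eq:B}
\mathcal Bg(\ell)=\frac{\ell^{5/2}}{\Gamma(5/2)}\int_{u_g}^\infty e^{-\ell u}\,\Psi^g(u)\,du .
\end{equation}
The next lemma is the link between $\CLE_4$ and MQM.

\begin{lemma}\label{lem:contour}
Let $\widetilde\Phi=\sum_I\cos(\pi q_I)\Phi_I\lambda^I$ and $\Psi=\Psi^{\widetilde\Phi}$. Then $\Psi_\emptyset(u_0)=0<\Psi_\emptyset'(u_0)$, and $\mathcal B\widetilde\Phi=\Phi$.
\end{lemma}
\begin{proof}
\emph{Step 1: Rotate the contour.} Continue $x(y)$ to $|\arg y|\le\pi$. Multiplying $y$ by $e^{\pm i\pi}$ multiplies $\lambda^Iy^{q_I}$ by $e^{\pm i\pi q_I}$. Hence
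$$\widetilde\Phi(\ell)=\frac12\sum_\pm\int_0^\infty\ell\,e^{\ell x(e^{\pm i\pi}y)}dy .$$
Let $u>u_0$ and let $k$ be large. We have $\Psi^{(k)}(u)=\frac{(-1)^k}{\Gamma(-3/2)}\int_0^\infty\ell^{k-5/2}e^{-u\ell}\,\widetilde\Phi(\ell)d\ell$. Integrating over $\ell$ first, and using $\Gamma(-\frac12)/\Gamma(-\frac32)=-\frac32$, we get
\begin{equation}\label{eq:rays}
\Psi^{(k)}(u)=\frac34\sum_\pm\int_0^{e^{\pm i\pi}\infty}\partial_u^k\,(u-x(y))^{1/2}\,dy .
\end{equation}
Here we take the principal branch of $(u-x_0(y))^{1/2}$.

Let $y_1<y_2$ be the solutions of $x_0(y)=u$. The principal branch is analytic in the upper and lower half planes, and its two boundary values on $(0,y_1)\cup(y_2,\infty)$ are opposite. Let $Y(u,y)$ equal $(u-x(y))^{1/2}$ in the upper half plane and $-(u-x(y))^{1/2}$ in the lower half plane. Then $Y$ is analytic on $\{|\arg y|<\pi\}\setminus[y_1,y_2]$. Define
$$\Theta(u)=\frac34\oint Y(u,y)\,dy,$$
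where the contour goes clockwise around $[y_1,y_2]$. The contour can be kept fixed as $u$ varies locally, so $\Theta$ is analytic near $[u_0,\infty)$.

For large $k$, the integrand in~\eqref{eq:rays} decays like a large power at $0$ and at $\infty$. We may thus rotate both rays to the positive axis, which gives $\Psi^{(k)}=\Theta^{(k)}$. So $\Theta-\Psi$ is a polynomial in $u$.

\emph{Step 2: The Laplace transform of $\Theta$.} We have $\Theta_\emptyset(u)=\frac32\int(u-x_0(y))_+^{1/2}dy$ for $u\ge u_0$. The minimum of $x_0$ is nondegenerate, so $\Theta_\emptyset(u_0)=0<\Theta'_\emptyset(u_0)$. Let $u_\Theta\in\cR$ be the corresponding zero of $\Theta$.

Let $\chi$ be a smooth function vanishing on $[U,\infty)$. Let $B\subset(0,\infty)$ be a compact interval that contains $\{x_0\le U\}$ in its interior. Regard the $\lambda_i$ for a moment as small real numbers. Then $x$ is strictly convex on $B$, and $\Theta(u)=\frac32\int_B(u-x(y))_+^{1/2}dy$ for $\min_Bx\le u\le U$. In particular $u_\Theta=\min_Bx$. By Fubini's theorem,
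$$\int_{u_\Theta}^\infty\chi(u)\Theta(u)\,du=\frac32\int_B\int_0^\infty\chi(x(y)+t)\,t^{1/2}dt\,dy .$$
Taking Taylor coefficients in $\lambda$ gives the same identity in $\cR$. By Step 1, $\Theta$ grows at most polynomially, so we may let $\chi$ tend to $e^{-\ell u}$ through smooth cutoffs. This yields
\begin{equation}\label{eq:laplace}
\int_{u_\Theta}^\infty e^{-\ell u}\,\Theta(u)\,du=\Gamma(\tfrac52)\,\ell^{-5/2}\,\Phi(\ell).
\end{equation}

\emph{Step 3: The polynomial vanishes.} By Lemma~\ref{lem:asymp}, the right side of~\eqref{eq:laplace} is $\Gamma(\frac52)\ell^{-5/2}+o(\ell^{-1})$ as $\ell\to0$. Since $\Psi(u)-u^{3/2}\to0$ as $u\to\infty$, the integral $\int_{u_\Theta}^\infty e^{-\ell u}\Psi(u)du$ has the same expansion. The Laplace transform of a nonzero polynomial is not $o(\ell^{-1})$. Hence $\Theta=\Psi$, and~\eqref{eq:laplace} is the claim.
\end{proof}

For $g_1,\dots,g_k\in\cG$, define
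$$\cT_k(g_1,\dots,g_k)(\ell)=\bbE_\ell\Big[\sum_{j_1,\dots,j_k\text{ distinct}}\ \prod_{i=1}^kg_i(\ell_{j_i})\prod_{j\notin\{j_1,\dots,j_k\}}\Phi_\emptyset(\ell_j)\Big],\qquad\cT=\cT_1 .$$

\begin{lemma}\label{lem:levy}
These expectations converge absolutely. We have
\begin{equation}\label{eq:kernel}
\cT g(\ell)=\int_0^\infty K(\ell,b)\,e^{-u_0(\ell+b)}g(b)\,db,\qquad K(\ell,b)=\frac{(\ell/b)^{5/2}}{\pi(\ell+b)} .
\end{equation}
For $k\ge2$, the function $\cT_k(g_1,\dots,g_k)$ is $\ell^{5/2}e^{-u_0\ell}$ times a polynomial in $\ell$. Moreover, $\Phi$ satisfies the \emph{loop equation}
\begin{equation}\label{eq:loopeq}
\Phi_I=\sum_{P}\cT_{|P|}\big((\cos(\pi q_J)\Phi_J)_{J\in P}\big)\qquad(I\neq\emptyset),
\end{equation}
where $P$ runs over the set partitions of $I$.
\end{lemma}
\begin{proof}
By multilinearity we may assume $g_i\ge0$. Let $g=\Phi_\emptyset+\sum_it_ig_i$ with small $t_i\ge0$. The function $\Psi^g$ is convex. By Lemma~\ref{lem:contour}, it has a zero $u_g$ near $u_0$ with positive slope, and $u_g$ is analytic in $(t_i)$.

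For $u\ge u_g$, the process $e^{-u\zeta_t-t\Psi^g(u)}\prod_{v\le t}g(\Delta\zeta_v)$, with the product over jump times, is a martingale of mean one. Under the tilted law, $\zeta$ has no negative jumps and has mean $-(\Psi^g)'(u)<0$ per unit time, so $\tau<\infty$. Therefore
$$\bbE\Big[e^{-\tau\Psi^g(u)}\prod_{v\le\tau}g(\Delta\zeta_v)\Big]=e^{-u\ell}.$$
Integrate against $d\Psi^g(u)$ over $[u_g,\infty)$, integrate by parts, and divide by $\bbE[\tau^{-1}]=\Gamma(\frac52)\ell^{-3/2}$. We obtain
\begin{equation}\label{eq:product}
\bbE_\ell\Big[\prod_jg(\ell_j)\Big]=\mathcal Bg(\ell).
\end{equation}

The left side is a power series in $(t_i)$ with nonnegative coefficients, and the coefficient of $t_1\cdots t_k$ is $\cT_k(g_1,\dots,g_k)$. Since $\Gamma(\frac52)\Gamma(-\frac32)=\pi$,
$$\partial_{t_1}\mathcal Bg(\ell)=\frac{\ell^{5/2}}\pi\int_{u_g}^\infty e^{-\ell u}\int_0^\infty e^{-ub}g_1(b)\,b^{-5/2}\,db\,du .$$
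At $t=0$ this is~\eqref{eq:kernel}. Further derivatives act only through $u_g$, which gives the statement for $k\ge2$. By multilinearity, \eqref{eq:product} holds in $\cR$ for $g=\widetilde\Phi$. Together with Lemma~\ref{lem:contour}, its $\lambda^I$ coefficient is~\eqref{eq:loopeq}.
\end{proof}

We extend $\cT$ to nonnegative functions by~\eqref{eq:kernel}. It is symmetric with respect to $\ell^{-5}d\ell$. Letting $\hat\mu\downarrow0$ shows that $K(\ell,b)db$ is the intensity of $(\ell_j)$ under $\bbP_\ell$. Hence, as in~\cite{CCM20},
\begin{equation}\label{eq:biggins}
\bbE_1\Big[\sum_j\ell_j^{2+s}\Big]=\int_0^\infty K(1,b)\,b^{2+s}db=\frac1{\cos(\pi s)},\qquad|s|<\tfrac12 .
\end{equation}
So $p_s(db)=\cos(\pi s)K(1,b)b^{2+s}db$ is a probability measure, and differentiating in $s$ gives $p_s[\log b]=\pi\tan(\pi s)$. For $0<s<\frac12$, put
$$k_s(\ell)=\frac{\ell^2}{\Gamma(s)}\int_0^\infty y^{s-1}e^{-\ell x_0(y)}dy .$$
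Then $k_s(\ell)\le\ell^{2-s}$, and the ratio of the two sides tends to $1$ as $\ell\to0$. Also $\Phi_{\{i\}}=-\Gamma(|q_i|)k_{|q_i|}$ for either sign of $q_i$.

\begin{lemma}\label{lem:T}
Let $0<s<\frac12$ and $\cT^{(s)}=\cos(\pi s)\cT$.
\begin{enumerate}[(i)]
\item $k_s$ is the only solution of $\cT^{(s)}g=g$ such that $\ell^{s-2}g(\ell)$ is bounded and tends to $1$ at $0$. Moreover, $(\cT^{(s)})^m\ell^{2-s}$ decreases to $k_s$ as $m\to\infty$.
\item If $|g(\ell)|\le C\ell^2$ and $0\le\theta<1$, then $\sum_m\theta^m\cT^m|g|<\infty$.
\item Suppose $\ell^{-2-s}g(\ell)$ is bounded and tends to $\beta$ at $0$. Suppose also that $N=g-\cT^{(s)}g$ satisfies $\int_0^\infty\ell^{-3-s}|N(\ell)|d\ell<\infty$. Then
$$\lim_{m\to\infty}\int_0^\infty\ell^{-3-s}\,(\cT^{(s)})^mN(\ell)\,d\ell=\beta\,\pi\tan(\pi s).$$
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The case $|I|=1$ of~\eqref{eq:loopeq} says that $\cT^{(s)}k_s=k_s$. Write the difference of two solutions as $\ell^{2-s}\delta(\ell)$, where $\delta$ is bounded and $\delta(0+)=0$. Dropping the exponential in~\eqref{eq:kernel} gives $|\delta(\ell)|\le\bbE|\delta(\ell b_1\cdots b_m)|$, where the $b_i$ are i.i.d.\ with law $p_{-s}$. The product tends to $0$ almost surely, so $\delta=0$. By~\eqref{eq:biggins}, the iterates of $\ell^{2-s}$ decrease. Their limit is a fixed point lying between $k_s$ and $\ell^{2-s}$, so it equals $k_s$.

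(ii) By~\eqref{eq:kernel}, $\cT|g|\le Ce^{-u_0\ell}\min(\ell^2,\ell^{3/2})\le C_\sigma k_\sigma$ for every $\sigma\in(0,\frac12)$. Choose $\sigma$ with $\cos(\pi\sigma)>\theta$ and apply (i).

(iii) By symmetry and (i), the limit equals $\int_0^\infty\ell^{-5}k_sN\,d\ell$. Let
$$\Xi(\ell,b)=\cos(\pi s)\,\ell^{-5}k_s(\ell)K(\ell,b)e^{-u_0(\ell+b)}g(b).$$
Symmetry and $\cT^{(s)}k_s=k_s$ give $\int\Xi(\ell,b)d\ell=b^{-5}k_s(b)g(b)$. Hence
$$\int_\e^\infty\ell^{-5}k_sN\,d\ell=\iint_{\ell<\e<b}\Xi-\iint_{b<\e<\ell}\Xi .$$
Rescale both variables by $\e$ and let $\e\to0$. The rescaled integrand converges to $\beta\cos(\pi s)\ell^{-3-s}K(\ell,b)b^{2+s}$. It is dominated by a multiple of $\ell^{-3-s}K(\ell,b)b^{2+s}$, which is integrable on both regions since $p_s[|\log b|]<\infty$. The limit is therefore $\beta\,p_s[\log b]$.
\end{proof}

\section{Conformal welding along the $\SLE_4$ loop}\label{sec:weld}
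In this section we show that an $\SLE_4$ loop on the critical Liouville sphere encloses a quantum disk. We need only this cutting direction of the welding. Let $|s|<\frac12$, write $|D|$ for Euclidean area, and put
$$H(\eta;z,w)=|D_\eta|^{-2}\,1_{z,w\in D_\eta}.$$
Let $\cW_s$ be the law of the quantum surface $S=(D_\eta,\phi)$ under $H(\eta;0,1)\,\LF_s(d\phi)\,\fm_s(d\eta)$. The factor $H$ removes the affine symmetry, in the following sense.

\begin{lemma}\label{lem:unfold}
Let $n\ge2$ and $\alpha_1,\dots,\alpha_n\in[0,2)$. Let $Y(\eta,z)\ge0$ and $F(\phi,\eta,z)\ge0$ be functions, where $z=(z_1,\dots,z_n)$. Suppose that for every $g(w)=aw+b$,
$$Y(g(\eta),g(z))=|a|^{-\frac12\sum_i(2-\alpha_i)^2}Y(\eta,z),\qquad F(\phi,g(\eta),g(z))=F(\phi\cdot g,\eta,z).$$
Then, with $(z_1,z_2)=(0,1)$ on the right side,
$$\int\fm_s(d\eta)H(\eta;0,1)\,\LF_s\Big[\int FY\prod_{i=1}^nM_{\alpha_i}(dz_i)\Big]=\int\prod_{i=3}^nd^2z_i\int\fm_s(d\eta)\,Y(\eta,z)\,\LF_s^{(\alpha_i,z_i)_i}[F].$$
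\end{lemma}
\begin{proof}
Apply~\eqref{eq:palm} on the left. Write the $n$ points as $g(0),g(1),g(z_3),\dots,g(z_n)$ and the loop as $g(\eta)$. The Jacobian is $|a|^{2n-4}$, and $\fm_s$ contributes $|a|^{s^2/2}$. Also $H(g(\eta);0,1)=|a|^{-4}H(\eta;g^{-1}(0),g^{-1}(1))$. Using~\eqref{eq:cov} and the scaling of $Y$, we obtain the right side with the extra factor
$$\int|a|^{-6}H\big(\eta;g^{-1}(0),g^{-1}(1)\big)\,d^2a\,d^2b=\int H(\eta;z,w)\,d^2z\,d^2w=1.\qedhere$$
\end{proof}

For $0<q<\frac12$ and a quantum surface $S=(D,\phi)$, let $T_q(S)$ be the total mass of the measure $T_q(dz)=\CR(D,z)^{-q^2/2}M_{2-q}(dz)$.

\begin{proposition}\label{prop:weld}
There is a continuous function $\mathsf c:(-\frac12,\frac12)\to(0,\infty)$ such that
\begin{equation}\label{eq:weld}
\cW_s=\mathsf c(s)\int_0^\infty\ell^{-3-s}\,\QD_\ell\,d\ell .
\end{equation}
Moreover, $\mathsf c(-q)\,\QD_1[T_q]=\mathsf R(q)/\pi$ for $0<q<\frac12$.
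\end{proposition}
\begin{proof}
For a surface $S$, let $(S_j)$ be the surfaces cut out by an independent $\CLE_4$. Let $\widehat S$ be $S$ rescaled to have unit boundary length.

\emph{Step 1: Invariance and absolute continuity.} For $G\ge0$, apply Lemma~\ref{lem:unfold} with $n=2$, $\alpha_1=\alpha_2=0$, $Y=H$ and
$$FY=\bbE\Big[\sum_{\eta'}G(D_{\eta'},\phi)H(\eta';z_1,z_2)\Big],$$
where the sum is over a $\CLE_4$ in $D_\eta$. Together with~\eqref{eq:reverse}, this gives
\begin{equation}\label{eq:eigen}
\cos(\pi s)\,\cW_s\Big[\bbE\sum_jG(S_j)\Big]=\cW_s[G].
\end{equation}
By Theorem A and~\eqref{eq:biggins}, the measure $\int\ell^{-3-s}\QD_\ell\,d\ell$ satisfies the same identity.

Let $\mathcal N$ be a set of surfaces that is $\QD_\ell$-null for almost every $\ell$. Consider $\psi+c$, where $\psi$ is as in Section~\ref{subsec:qd} and $c$ is sampled from Lebesgue measure. By Theorem A, almost everywhere no $\CLE_4$ loop encloses a surface in $\mathcal N$. On compact subsets of $(0,\infty)\times(0,\pi)$, the law of $\psi+c$ is equivalent to that of a GFF plus $c$. Each loop is compactly contained in the strip, and the $\CLE_4$ is translation invariant. So the same conclusion holds for every field on the strip that is locally absolutely continuous with respect to a GFF plus $c$. This applies to $(D_\eta,\phi)$ after mapping it to the strip. By~\eqref{eq:eigen}, $\cW_s[\mathcal N]=0$.

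In particular, the boundary length $L$ is defined $\cW_s$-almost everywhere. Adding a constant $c$ to the field multiplies $\cW_s$ by $e^{(2+s)c}$. Hence the law of $(L,\widehat S)$ under $\cW_s$ is a product $\ell^{-3-s}d\ell\otimes w_s$, with $w_s\ll\QD_1$. We must show that $w_s$ is a finite multiple of $\QD_1$.

\emph{Step 2: A Gaussian computation.} Let $0<q<\frac12$. For a point $z$ of $S$, embed $S$ in $\bbD$ with $z$ at $0$. Let $v(z)$ be the limit as $\rho\uparrow1$ of the average of the field on $\rho\,\partial\bbD$. We claim that
\begin{equation}\label{eq:twopoint}
w_s\Big[\int e^{(q+s)v(z)}\,T_q(dz)\Big]=\frac{\mathsf R(s)}\pi .
\end{equation}
Fix a loop with $0\in D_\eta\subset\bbD$, and let $r=r(\eta)$. Under $\LF_s^{(2-q,0)}$, the field in $\bbD$ is $h-(2-q)\log|\cdot|+c$, where $c$ has law $2e^{-(q+s)c}dc$. By the Markov property of $h$, we have $v(0)=c+\xi+q\log r$, where $\xi$ is an independent centered Gaussian with variance $\log(1/r)$. So $v(0)$ has law
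$$2\,r^{(q^2-s^2)/2}\,e^{-(q+s)v}dv .$$
By~\eqref{eq:cov}, this remains true without the assumption $D_\eta\subset\bbD$.

Apply Lemma~\ref{lem:unfold} with $(\alpha_1,\alpha_2)=(2-q,0)$, $Y=\CR(D_\eta,z_1)^{-q^2/2}|D_\eta|^{-1}1_{z_1,z_2\in D_\eta}$ and $F=\chi(v(z_1))$ for a test function $\chi\ge0$. We get
$$\cW_s\Big[\int\chi(v(z))\,T_q(dz)\Big]=2\,\fm\Big[\Big(\frac{\cp(\eta)}{r(\eta)}\Big)^{s^2/2}\frac{1_{0,1\in D_\eta}}{|D_\eta|}\Big]\int\chi(v)e^{-(q+s)v}dv .$$
The functions $2\pi1_{1\in D_\eta}/|D_\eta|$ and $1_{1\le r(\eta)\le e}$ both integrate to $1$ along each orbit $(a\eta)_{a\in\bbC^*}$, with respect to $d^2a/(2\pi|a|^2)$. Hence the prefactor on the right is $\mathsf R(s)/\pi$. By the product form in Step 1, the left side is $\int\chi(v)e^{-(q+s)v}dv$ times the left side of~\eqref{eq:twopoint}. This proves the claim.

\emph{Step 3: The case $s=-q<0$.} By (a), we have $\cos(\pi q)\bbE[\sum_jT_q(S_j)\mid S]=T_q(S)$. The same computation restricted to compact sets shows that each $T_q(S_j)$ is finite. By Theorem A, $0<T_q<\infty$ almost surely under $\QD_1$. Thus
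$$\mathcal PG(S)=\frac{\cos(\pi q)}{T_q(S)}\,\bbE\Big[\sum_jT_q(S_j)\,G(\widehat S_j)\,\Big|\,S\Big]$$
is a Markov kernel on surfaces of unit boundary length. Since $T_q$ scales like $L^{2-q}$, \eqref{eq:eigen} and its analog for quantum disks show that $T_q\,w_{-q}$ and $T_q\,\QD_1$ are both $\mathcal P$-invariant. The first of these is finite by~\eqref{eq:twopoint}.

Let $\Delta=dw_{-q}/d\QD_1$. Sample $S$ from $T_q\,\QD_1$ and $S'$ from $\mathcal P(S,\cdot)$. Then $S$ and $S'$ have the same law, $\Delta(S)$ is integrable, and the conditional expectation of $\Delta(S)$ given $S'$ is $\Delta(S')$. So equality holds in Jensen's inequality for the strictly convex function $x^2/(1+x)$. It follows that $\Delta(S)=\Delta(S')$ almost everywhere.

Hence, almost surely under $\QD_1$, we have $\Delta(\widehat S_j)=\Delta(S)$ for all $j$. By Theorem A, $\widehat S_1$ and $\widehat S_2$ are independent with law $\QD_1$. So $\Delta$ is a constant, which we call $\mathsf c(-q)$. The formula for $\QD_1[T_q]$ is now~\eqref{eq:twopoint}.

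\emph{Step 4: Change the insertion at infinity.} Let $B$ be the smallest disk containing $\eta$, and let $\rho$ be its radius. Let $y$ be $2\log\rho$ plus the average of $\phi$ on $\partial B$. By~\eqref{eq:cov}, we have $\LF_s=\rho^{-s^2/2}e^{-sy}\,\LF_0$ on the $\sigma$-algebra generated by $\phi|_B$. Note that $4\cp(\eta)\ge\rho$. Let $U$ be $y$ plus a conditionally independent centered Gaussian of variance $\log(4\cp(\eta)/\rho)$. Let $\mathbf W$ be the joint law of $(U,S)$ when $s=0$. Then
$$\cW_s[G]=4^{-s^2/2}\,\mathbf W[e^{-sU}G(S)].$$
By Step 3, for every set $E$ and every $s\in(-\frac12,0)$,
$$\mathbf W[e^{-sU};\ \widehat S\in E,\ 1\le L\le2]=\QD_1[E]\ \mathbf W[e^{-sU};\ 1\le L\le2]<\infty .$$
By uniqueness of Laplace transforms, the equality holds for all $s$. So $w_s=\mathsf c(s)\QD_1$ with $\mathsf c(s)\in(0,\infty]$. By~\eqref{eq:twopoint}, $\mathsf c(s)$ is finite for $|s|<\frac12$. It is continuous because it is a finite Laplace transform times a continuous function.
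\end{proof}

\section{String amplitudes via conformal welding}\label{sec:amp}
We now prove Theorems~\ref{thm:sphere} and~\ref{thm:disk}. We first obtain them up to factors given by the positive continuous function
\begin{equation}\label{eq:a}
\mathsf a(s)=\pi^2\,\Gamma(1+s)\,\mathsf c(s)/\mathsf R(s),\qquad|s|<\tfrac12 .
\end{equation}
At the end we show that $\mathsf a\equiv1$.

\subsection{The matter partition function and $\CLE_4$}
Fix distinct points $(z_i)_{i\in I}$ in $D$ and a $\CLE_4$ in $D$. Let $I_j=\{i\in I:z_i\in D_j\}$. Let $\mathcal S$ be the event that the points do not all lie in the same $D_j$. Define
$$Z^\circ_D=\bbE\Big[1_{\mathcal S}\prod_j\cos(\pi q_{I_j})Z_{D_j}(z_{I_j})\Big],\qquad\overline Z{}^\circ_D=\bbE\Big[1_{\mathcal S}\prod_jZ_{D_j}(z_{I_j})\Big].$$
We set $Z_D=Z_D^\circ=\overline Z{}^\circ_D=0$ if some $z_i\notin D$. For a function $Y$ of the domain, let $\cK Y_D=\bbE[Y_{D(z_i)}]$ with $i=\min I$.

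\begin{lemma}\label{lem:matter}
If $|I|\ge2$, then $Z=\sum_{m\ge0}\cos^m(\pi q_I)\,\cK^mZ^\circ$, and $\sum_m\cK^m\overline Z{}^\circ<\infty$.
\end{lemma}
\begin{proof}
Let $\delta$ be half the minimal distance between the points. Put $d_i(D)=\min(\delta,\dist(z_i,\partial D))$ and $V(D)=\prod_id_i(D)^{-q_i^2/2}$. Choose $p>1$ with $pq_i^2<\frac14$ for all $i$. Apply (b) to the disks $B(z_i,d_i(D))$, and then use (a) and Koebe's theorem. This gives
\begin{equation}\label{eq:V}
\bbE\Big[\prod_id_i(D(z_i))^{-pq_i^2/2}\Big]\le C_0V(D)^p,
\end{equation}
where $C_0$ does not depend on $D$.

Let $X$ be the GFF in (c). Let $X_\e$ be its convolution with a smooth radial mollifier at scale $\e$, chosen so that $\operatorname{Var}X_\e(z)=\log(\CR(D,z)/\e)$. For small $\e$, the variable $\prod_k\e^{-q_k^2/2}e^{iq_kX_\e(z_k)}$ has mean $Z_D$. Its conditional expectation given the loops equals $\prod_j\cos(\pi q_{I_j})Z_{D_j}(z_{I_j})$ as soon as each mollifier is supported in its domain $D(z_k)$.

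For all small $\e$, that conditional expectation is bounded in modulus by $C\prod_id_i(D(z_i))^{-q_i^2/2}$. Indeed, the conditional variance of the mollified field $\sum_jX_j$ at $z_i$ is at least $\log(d_i(D(z_i))/\e)-C$, and the conditional covariances lie in $[0,G_D(z_i,z_k)]$. By~\eqref{eq:V} and dominated convergence,
\begin{equation}\label{eq:onestep}
Z_D=\bbE\Big[\prod_j\cos(\pi q_{I_j})Z_{D_j}(z_{I_j})\Big]=Z_D^\circ+\cos(\pi q_I)\,\cK Z_D .
\end{equation}

We iterate this identity. Suppose $1,2\in I$, and let $D^m$ be the $m$-th nested domain around $z_1$. On subdomains of $D$, both $Z$ and $\overline Z{}^\circ$ are at most $CV$. By H\"older's inequality and~\eqref{eq:V},
$$\cK^mZ_D+\cK^m\overline Z{}^\circ_D\le C\,C_0^{m/p}\ \bbP[z_2\in D^m]^{1-1/p}.$$
Map $(D^{m-1},z_1)$ conformally to $(\bbD,0)$, and let $\rho_m$ be the maximal modulus on the image of $\partial D^m$. The $\rho_m$ are i.i.d.\ and less than $1$. By the Schwarz lemma, $z_2\in D^m$ implies $\rho_1\cdots\rho_m\ge|w|$, where $w$ is the image of $z_2$ for $m=1$. So $\bbP[z_2\in D^m]\le|w|^{-t}\bbE[\rho_1^t]^m$ for every $t>0$. This decays faster than any exponential in $m$, and both claims follow.
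\end{proof}

The next lemma shows how the Coulomb gas factor on the sphere arises from the loop measure.

\begin{lemma}\label{lem:coulomb}
Let $I=[n]$ with $n\ge2$, let $z_1=0$, and suppose $s=|q_0|\in(0,\frac12)$. If $\fm_s[\overline Z{}^\circ_{D_\eta}]<\infty$, then
$$\fm_s[Z^\circ_{D_\eta}]=J(s)\prod_{1\le i<j\le n}|z_i-z_j|^{q_iq_j},\qquad J(s)=\mathsf R(s)\,\frac{\pi\tan(\pi s)}s .$$
\end{lemma}
\begin{proof}
We restrict to loops around $0$ and write $\cK_s=\cos(\pi s)\cK$. For $R>0$, define the entrance measure
$$e_R[Y]=\fm_s\big[1_{r>R}\ \cK_s(1_{r\le R}Y)\big].$$
Let $(\eta_m)$ be the $\cK_s^*$-chain, with $\eta_0$ sampled from $\fm_s$. By~\eqref{eq:reverse}, $e_R[\cK_s^mY]$ is the integral of $Y(\eta_0)$ over the event $r(\eta_m)\le R<r(\eta_{m+1})$. Since $r(\eta_m)\uparrow\infty$, summing over $m$ and using Lemma~\ref{lem:matter} gives
$$e_R[Z]=\fm_s[Z^\circ;\ r\le R]\longrightarrow\fm_s[Z^\circ]\qquad(R\to\infty).$$
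In the same way, for fixed $R_0<R$, the quantity $e_R[Z;\ r\le R_0]$ is at most the integral of $\overline Z{}^\circ(\eta_0)$ over the event that $r(\eta_m)$ jumps from $(0,R_0]$ to $(R,\infty)$. This tends to $0$ as $R\to\infty$.

Under $r^{-s^2/2}\fm_s$, the law of $\log r$ is $\mathsf R(s)$ times Lebesgue measure. By (a),
$$e_R[r^{-s^2/2}]=\mathsf R(s)\cos(\pi s)\,\bbE\big[\varrho^{-s^2/2}\log(1/\varrho)\big]=J(s),$$
and the contribution of $\{r\le R_0\}$ again tends to $0$ as $R\to\infty$. On $\{r>R_0\}$, Koebe's distortion theorem gives
$$Z_{D_\eta}=r^{-s^2/2}\prod_{i<j}|z_i-z_j|^{q_iq_j}\,\big(1+O(1/R_0)\big).$$
Let $R\to\infty$ and then $R_0\to\infty$.
\end{proof}

\subsection{The disk}
\begin{proposition}\label{prop:disk}
For admissible momenta and $I\subset[n]$,
\begin{equation}\label{eq:diskA}
F_I=(-1)^{|I|}\prod_{i\in I}\frac{\Lambda(q_i)}{\mathsf a(-|q_i|)}\cdot\Phi_I .
\end{equation}
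\end{proposition}
\begin{proof}
For a function $Y_D(z_I)$ with the same conformal covariance as $Z_D(z_I)$, write
$$\{Y\}(\ell)=\QD_\ell\Big[e^{-\mu A}\int Y_D(z_I)\prod_{i\in I}M_{\alpha_i}(dz_i)\Big].$$
Thus $F_I=\{Z\}$. The $\CLE_4$ is independent of the field and surrounds each fixed point, so $A=\sum_jA_\phi(D_j)$ almost surely. Theorem A and~\eqref{eq:area} then give
\begin{equation}\label{eq:transfer}
\{\cK Y\}=\cT\{Y\},\qquad N_I:=\{Z^\circ\}=\sum_{|P|\ge2}\cT_{|P|}\big((\cos(\pi q_J)F_J)_{J\in P}\big),
\end{equation}
whenever the terms converge absolutely. Likewise, $\overline N_I:=\{\overline Z{}^\circ\}$ is the same sum without the cosines.

Suppose first that $I=\{i\}$, and put $q=|q_i|$. By (a) and~\eqref{eq:transfer}, we have $F_I=\cos(\pi q)\cT F_I$. By scaling, $\ell^{q-2}F_I(\ell)=\QD_1[e^{-\mu\ell^2A}T_q]$, which increases to $\QD_1[T_q]$ as $\ell\downarrow0$. By Proposition~\ref{prop:weld} and~\eqref{eq:a}, this limit is $\pi\Gamma(1-q)/\mathsf a(-q)$. Now Lemma~\ref{lem:T}(i) and $\Phi_I=-\Gamma(q)k_q$ give~\eqref{eq:diskA}.

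Let $|I|\ge2$, and assume~\eqref{eq:diskA} for all proper subsets $J$ of $I$. Then these $F_J$, for $J\ne\emptyset$, belong to $\cG$. By Lemma~\ref{lem:levy},
\begin{equation}\label{eq:Nbound}
|N_I|\le\overline N_I\le C\min(\ell^{5/2},1).
\end{equation}
Put $\theta=\cos(\pi q_I)$. Admissibility gives $|\theta|<1$, so $\sum_m|\theta|^m\cT^m\overline N_I<\infty$ by Lemma~\ref{lem:T}(ii). We may therefore integrate the series in Lemma~\ref{lem:matter} term by term, and we get
\begin{equation}\label{eq:neumann}
F_I=\sum_{m\ge0}\theta^m\cT^mN_I .
\end{equation}
Let $\widehat F_I$ be the right side of~\eqref{eq:diskA}. By the loop equation~\eqref{eq:loopeq} and the induction hypothesis, $\widehat F_I=N_I+\theta\,\cT\widehat F_I$. By Lemma~\ref{lem:asymp}, $|\widehat F_I|\le C\ell^2$. So $\theta^m\cT^m\widehat F_I\to0$ by Lemma~\ref{lem:T}(ii). Iterating shows that $\widehat F_I$ is also given by the series~\eqref{eq:neumann}.
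\end{proof}

\subsection{The sphere}
\begin{proposition}\label{prop:sphere}
In the setting of Theorem~\ref{thm:sphere}, the integral~\eqref{eq:amp} converges, and
$$\cA=\frac{\mathsf a(|q_0|)}{\prod_{i=1}^n\mathsf a(-|q_i|)}\cdot\frac1{\pi^3}\prod_{i=0}^n\Lambda(q_i)\cdot\cA^{\MQM}.$$
\end{proposition}
\begin{proof}
Let $I=[n]$, $s=|q_0|$ and $(z_1,z_2)=(0,1)$. Write $dz=\prod_{i\ge3}d^2z_i$. For a domain $D$, put
$$\mathcal L_z(D)=\LF_s^{(\alpha_i,z_i)_i}\big[e^{-\mu A_\phi(D)}\big].$$
This is decreasing in $D$, and $\mathcal L_z(\bbC)>0$ is the correlation function in~\eqref{eq:amp}. By Lemma~\ref{lem:unfold} and Proposition~\ref{prop:weld}, every $Y\ge0$ with the covariance of $Z$ satisfies
\begin{equation}\label{eq:master}
\int dz\int\fm_s(d\eta)\,Y_{D_\eta}(z)\,\mathcal L_z(D_\eta)=\mathsf c(s)\int_0^\infty\ell^{-3-s}\,\{Y\}(\ell)\,d\ell .
\end{equation}
For $Y=\overline Z{}^\circ$, the right side is finite by~\eqref{eq:Nbound}, since $s<\frac12$. In particular, Lemma~\ref{lem:coulomb} applies for almost every $z$. Therefore~\eqref{eq:amp} converges, and
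$$J(s)\,\cA=\int dz\int\fm_s(d\eta_0)\,Z^\circ_{D_{\eta_0}}(z)\,\mathcal L_z(\bbC).$$

Run the $\cK_s^*$-chain $(\eta_m)$ from $\eta_0$. The domains $D_{\eta_m}$ increase to $\bbC$. So $\mathcal L_z(D_{\eta_m})$ decreases to $\mathcal L_z(\bbC)$, and the integrable term $m=0$ dominates. Using dominated convergence, then~\eqref{eq:reverse}, and then~\eqref{eq:master} and~\eqref{eq:transfer}, we get
\begin{align*}
J(s)\,\cA&=\lim_{m\to\infty}\int dz\int\fm_s(d\eta_0)\,Z^\circ_{D_{\eta_0}}(z)\,\bbE\big[\mathcal L_z(D_{\eta_m})\mid\eta_0\big]\\
&=\lim_{m\to\infty}\int dz\int\fm_s(d\eta)\,\big(\cK_s^mZ^\circ\big)_{D_\eta}(z)\,\mathcal L_z(D_\eta)\\
&=\mathsf c(s)\lim_{m\to\infty}\int_0^\infty\ell^{-3-s}\,(\cT^{(s)})^mN_I(\ell)\,d\ell .
\end{align*}

By~\eqref{eq:neumann}, $N_I=F_I-\cT^{(s)}F_I$. By Proposition~\ref{prop:disk}, Lemma~\ref{lem:asymp} and~\eqref{eq:mqm}, the function $\ell^{-2-s}F_I(\ell)$ is bounded, and its limit at $0$ is
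$$\beta=\Gamma(1-s)\prod_{i=1}^n\frac{\Lambda(q_i)}{\mathsf a(-|q_i|)}\cdot\cA^{\MQM}.$$
Lemma~\ref{lem:T}(iii) now gives $J(s)\cA=\mathsf c(s)\,\beta\,\pi\tan(\pi s)$, that is, $\cA=s\,\mathsf c(s)\beta/\mathsf R(s)$. Finally, \eqref{eq:a} gives $s\,\Gamma(1-s)\,\mathsf c(s)/\mathsf R(s)=\pi^{-3}\mathsf a(s)\Lambda(s)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:sphere} and~\ref{thm:disk}]
By Propositions~\ref{prop:disk} and~\ref{prop:sphere}, it remains to show that $\mathsf a\equiv1$. Let $q,s>0$ with $q+s<\frac12$. Take $n=2$ and $(q_0,q_1,q_2)=(-s,-q,q+s)$. Comparing Proposition~\ref{prop:sphere} with Lemma~\ref{lem:dozz} gives
$$\mathsf a(s)=\mathsf a(-q)\,\mathsf a(-q-s).$$
The function $\mathsf a$ is positive and continuous. Letting $s\to0$ gives $\mathsf a(0)=\mathsf a(-q)^2$, and then letting $q\to0$ gives $\mathsf a(0)=1$. Hence $\mathsf a=1$ on $(-\frac12,0]$. The displayed identity then gives $\mathsf a=1$ on $(0,\frac12)$.
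\end{proof}

\end{document}
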